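# Inference for local parameters in four-dimensional convex regression

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the least squares estimator (LSE) $\widehat f_n$ of a convex regression function $f_0$ of four covariates. At an interior point $x_0$ where the Hessian $H_0$ of $f_0$ is positive definite, we prove that the estimation error is asymptotically a linear smoother of the noise, with an explicit kernel and a bandwidth that the LSE selects by itself. In particular,
$$(n\log n)^{1/4}\big(\widehat f_n(x_0)-f_0(x_0)\big)\rightsquigarrow \mathcal N\bigg(0,\ \frac{\sigma\,(\det H_0)^{1/4}}{\pi\sqrt{3p_X(x_0)}}\bigg),$$
where $\sigma$ is the standard deviation of the errors and $p_X$ is the design density. The gradient and the anti-mode are also asymptotically normal, at the rate $n^{1/8}(\log n)^{3/8}$. The nuisance parameters can be read off from the fit. This gives confidence sets with asymptotically exact coverage for all three local parameters, using normal and chi-square critical values. The proof shows that the convexity constraint homogenizes to an effective energy proportional to $\det(D^2f)^{1/4}$, and that this energy governs the fluctuations of the LSE.

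## 1. Introduction

### 1.1. Overview

Consider the regression model
$$Y_i=f_0(X_i)+\xi_i,\qquad 1\le i\le n,\tag{1.1}$$
where $f_0$ is an unknown convex function on a convex body $\Omega\subset\mathbb R^d$. The convex LSE $\widehat f_n$ is any finite convex function minimizing $\sum_i(Y_i-f(X_i))^2$. We want to use it for inference on the value $f_0(x_0)$, the gradient $\nabla f_0(x_0)$, and the anti-mode, that is, the minimizer of $f_0$.

For $d=1$ this problem is well understood. Mammen [16] found the pointwise rate $n^{-2/5}$. Groeneboom, Jongbloed and Wellner [10, 11] found the non-Gaussian limit law; see also [7]. Deng, Han and Sen [5] normalized the errors by the length of a linear piece of $\widehat f_n$ and obtained pivotal limits for all three parameters. The limit theory relies on a characterization of $\widehat f_n$ through twice integrated partial sums, which has no direct analogue for $d\ge2$.

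For $d\ge2$ the published theory concerns consistency [15, 18] and global risk [12, 14]. Kur, Gao, Guntuboyina and Sen [14] show that, for lattice designs on polytopes, the LSE attains the $L_2$ rate $n^{-2/(d+4)}$ up to logarithms when $d\le4$, and is suboptimal when $d\ge5$. Multivariate limit laws and pivots are known for the block estimators of isotonic regression [6, 13], which have explicit formulas. Peng [17] obtains sup-norm rates for the multivariate Lipschitz LSE by local perturbations. We know of no published pointwise limit law for the convex LSE with more than one covariate.

This paper gives such a theory in the critical dimension $d=4$. The answer differs from the univariate one in kind. The limit is Gaussian, the estimator is asymptotically linear, and its error is smaller than $n^{-1/4}$ by the factor $(\log n)^{-1/4}$.

The following heuristic explains the result. Rescale so that the design has unit intensity, $\sigma=1$ and $H_0=I$. A convex function whose coarse Hessian is $M$ can fit some noise by oscillating at smaller scales. By affine invariance, the gain per unit volume from scales below $e^t$ must have the form $c(t)\det(M)^{1/4}$. Up to boundary terms,
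$$\int\det(I+D^2u)^{1/4}\approx\int\Big(1-\frac3{32}(\Delta u)^2\Big).$$
So the constraint acts on larger scales like a smoothing spline penalty, and the LSE should have an equivalent kernel in the sense of Silverman [19]. Fitting the noise at the next scale against this penalty gives $c'(t)=1/(3\pi^2c(t))$. In dimension four every scale contributes, so $c(t)$ grows like $\sqrt t$. The larger $c$ is, the smaller are the fluctuations of the coarse Hessian, and this justifies the linearization.

The difficulty is that the fluctuations are decided by the energy of a single scale. This is a fraction $1/\log n$ of the total, and any direct separation of scales loses at least as much. We avoid the loss by comparing the LSE with many penalized problems at widely separated scales. Each penalty creates an error as large as the effect we seek. These errors are nearly orthogonal, so they disappear on averaging.

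Several ideas come from other fields. Linearization in a critical dimension appears in optimal matching [1, 8, 9]. The use of local energies, primal and dual comparison problems, and Caccioppoli inequalities follows the variational theory of stochastic homogenization [2, 3]. Those results assume uniform convexity and do not apply to a hard constraint on the Hessian. Apart from classical inequalities, our proofs use only the consistency theorem of [18] and a moment inequality of [4].

Section 2 states the results. Section 3 introduces the periodic model behind them. The proofs are in the Appendix.

### 1.2. Notation

For symmetric $4\times4$ matrices, $A:B=\operatorname{tr}(AB)$, $|A|^2=A:A$, and $\mathring A=A-\frac14(\operatorname{tr}A)I$. Similarly, $\mathring D^2$ is the traceless Hessian. We write $\operatorname{div}^2S=\sum_{i,j}\partial_i\partial_jS_{ij}$. We put $F(M)=(\det M)^{1/4}$, so that
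$$\partial F(I+X)=\tfrac14(I-\mathring X)+O(|X|^2).\tag{1.2}$$
The ball with centre $y$ and radius $r$ is $\mathbb B(y,r)$. At a kink, $\nabla$ denotes any subgradient. The constant $C$ may change from line to line, and $\rightsquigarrow$ is weak convergence.

## 2. Asymptotically pivotal theory

### 2.1. Assumptions

From now on $d=4$, and $x_0$ is an interior point of $\Omega$.

**Assumption A.** The function $f_0$ is convex and bounded. Near $x_0$ it has Hölder continuous second derivatives, and $H_0=D^2f_0(x_0)$ is positive definite.

**Assumption B.** The $X_i$ are i.i.d. with a bounded density $p_X$ that is positive on $\Omega$ and Hölder continuous near $x_0$.

**Assumption C.** The $\xi_i$ are i.i.d., independent of the design, and sub-Gaussian, with mean zero and variance $\sigma^2>0$.

No bound or Lipschitz constraint is imposed on $\widehat f_n$.

### 2.2. Linearization and limit distributions

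Define
$$\tau_n^2=\frac{\sigma(\det H_0)^{1/4}}{\pi\sqrt{3p_X(x_0)\,n\log n}},\qquad h_n=\Big(\frac3{32}\,\tau_n^2\log n\Big)^{1/4}.\tag{2.1}$$
Let $\mathsf K$ be the kernel of $(1+\Delta^2)^{-1}$ on $\mathbb R^4$, with Fourier transform $1/(1+|\omega|^4)$. Put
$$\mathbb L_n(x)=\frac{\sqrt{\det H_0}}{n\,p_X(x_0)\,h_n^4}\sum_{i=1}^n\xi_i\,\mathsf K\bigg(\frac{H_0^{1/2}(x-X_i)}{h_n}\bigg).$$

**Theorem 2.1.** *Suppose Assumptions A–C hold. For each fixed $t\in\mathbb R^4$, at $x=x_0+h_nt$,*
$$\widehat f_n(x)-f_0(x)=\mathbb L_n(x)+o_{\mathbf P}(\tau_n),\qquad \nabla\widehat f_n(x)-\nabla f_0(x)=\nabla\mathbb L_n(x)+o_{\mathbf P}(\tau_n/h_n).$$

**Theorem 2.2.** *Suppose Assumptions A–C hold, and let $\tau_n'=\sqrt{\pi/8}\,\tau_n/h_n$. Then*
$$\bigg(\frac{\widehat f_n(x_0)-f_0(x_0)}{\tau_n},\ \frac{H_0^{-1/2}\big(\nabla\widehat f_n(x_0)-\nabla f_0(x_0)\big)}{\tau_n'}\bigg)\rightsquigarrow\mathcal N(0,I_5).\tag{2.2}$$
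*If $x_0=m_0$ minimizes $f_0$, and $\widehat m_n$ is any minimizer of $\widehat f_n$, then*
$$H_0^{1/2}(\widehat m_n-m_0)/\tau_n'\rightsquigarrow\mathcal N(0,I_4).\tag{2.3}$$

### 2.3. Confidence sets

Let $b_n=n^{-1/8}$, and let $e_1,\dots,e_4$ be the coordinate vectors. At a point $x$, estimate the Hessian by
$$\widehat H_{jk}=\frac1{4b_n^2}\sum_{s,s'=\pm1}ss'\,\widehat f_n\big(x+b_n(se_j+s'e_k)\big).$$
Let $\widehat p$ be the number of $i$ with $|X_i-x|_\infty\le b_n$, divided by $16nb_n^4$. Let $\widehat\sigma^2$ be the mean squared residual over these $i$. Substituting these estimates in (2.1) defines $\widehat\tau_n$ and $\widehat\tau_n'$. We take $x=x_0$ for the value and gradient, and $x=\widehat m_n$ for the anti-mode.

**Theorem 2.3.** *Under Assumptions A–C, the limits (2.2) and (2.3) remain valid with $\widehat H,\widehat\tau_n,\widehat\tau_n'$ in place of $H_0,\tau_n,\tau_n'$. Let $z_\delta$ and $q_\delta$ be the $(1-\delta)$-quantiles of $|\mathcal N(0,1)|$ and of $\chi^2_4$. Then*
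$$\big[\widehat f_n(x_0)\pm z_\delta\widehat\tau_n\big],\qquad\big\{g:|\widehat H^{-1/2}(g-\nabla\widehat f_n(x_0))|^2\le q_\delta\widehat\tau_n'^2\big\},\qquad\big\{m:|\widehat H^{1/2}(m-\widehat m_n)|^2\le q_\delta\widehat\tau_n'^2\big\}$$
*cover $f_0(x_0)$, $\nabla f_0(x_0)$ and $m_0$, respectively, with probability tending to $1-\delta$. For the last set we assume $x_0=m_0$.*

**Remark 2.4.** In [5], the proxy for $f_0''(x_0)$ has the right order but is not consistent, so new critical values have to be simulated. Here the second differences of the LSE are consistent even below its own bandwidth. No bias correction is needed.

**Remark 2.5.** The results concern $d=4$ only, and coverage is for fixed $f_0$. The remainders in our proof decay like a small power of $1/\log n$. We therefore make no claim about accuracy at moderate sample sizes.

## 3. Underlying machinery

### 3.1. Conventions

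The small parameter is $\mu\downarrow0$; in the application, $\mu\asymp n^{-1/2}$. Put
$$h=\mu^{-1/4},\qquad\ell=\log h,\qquad\Lambda=\exp\{(\log\ell)^2\},\qquad p_0=(\log\ell)^5 .$$
The symbol $\mathfrak n$ denotes any quantity that is $O(\ell^{-k})$ for every $k$. For example, $\ell^C\Lambda^{-1/2}=\mathfrak n$. An event holds *with overwhelming probability* (w.o.p.) if it fails with probability $O(h^{-k})$ for every $k$. In expressions $p^C$ and $p_0^C$ the exponent is absolute.

A *mass* is a number $\nu>0$, and its scale is $R=\nu^{-1/4}$. We work on flat tori $\mathbb T$ of bounded shape and side $L\ge\Lambda^2R/C$. Both $R$ and $L$ are always within a factor $\exp(\ell^{1/4})$ of $h$. The noise is $\xi=\sum_i\xi_i\delta_{x_i}$. Here $\{x_i\}$ is a unit Poisson process on $\mathbb T$, and the marks are i.i.d. sub-Gaussian with mean zero and variance one. Objects on $\mathbb T$ are extended periodically.

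We use three mollifiers at scale $s$:

- $\varphi_s=s^{-4}\varphi(\cdot/s)$, where $\varphi$ is a smooth radial density on the unit ball with $\varphi(0)>0$;
- $\theta_s$, the density proportional to $\exp(-\sqrt{1+|x|^2/s^2})$;
- $\mathsf P_s=\exp(-s^4\Delta^2)$, whose kernel and its derivatives decay like $\exp(-|x/s|^{4/3}/C)$.

A *weight at scale $s$* is a positive integrable function $\chi$ with $|D^j\chi|\le C\chi/s^j$ for $j\le3$. It is *standard*, with centre $y$, if $\chi(y)\asymp1$ and $\chi(x)\le Ce^{-|x-y|/(Cs)}$. We write
$$E_v=D^2(\chi v)-\chi D^2v .$$
All quantities below are polynomially bounded in $h$ w.o.p. Hence, in an estimate against a standard weight, hypotheses are needed only within distance $\ell^2s$ of the centre. Cutting off there costs $h^Ce^{-\ell^2/C}$, and we do not display these cut-offs.

### 3.2. The periodic problem

A *field* is a continuous matrix function $T$ with $I/2\le T\le2I$. Define
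$$\mathcal V(T,\nu)=\max\Big\{\langle\xi,v\rangle_{\mathbb T}-\frac\nu2\int_{\mathbb T}v^2:\ T+D^2v\ge0\Big\}.\tag{3.1}$$
Feasible functions are $CL$-Lipschitz, so there is a unique maximizer $v$. The map $T\mapsto\mathcal V$ is concave and nondecreasing. It therefore has a supergradient $S$, a positive semidefinite matrix measure that we call the *stress*. We call $(v,S)$ a *solution*, and $\phi=\nu v$ its *force*. For continuous $w$ and $B$,
$$\langle\xi-\phi,w\rangle\le\int S:B\qquad\text{whenever}\qquad D^2w+C(T+D^2v)+B\ge0\ \text{ for some }C.\tag{3.2}$$
Indeed, $v+\varepsilon w$ is feasible for $T+\varepsilon B$ when $\varepsilon$ is small. By periodization, (3.2) extends to exponentially decaying test functions on $\mathbb R^4$. Taking $B=-D^2w$ gives $\phi=\xi+\operatorname{div}^2S$. The *local energy* is
$$\mathcal W(\chi)=\langle\xi,\chi v\rangle-\frac\nu2\int\chi v^2 .$$

An *approximate solution* on a ball, with mass $\nu$, field $T$ and force $\phi$ (by default $\nu v$), is a pair $(v,S)$ with the following properties there:

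- $|v|\le\ell^CR^2$ and $T+D^2v\ge0$;
- $S\ge0$ has polynomial mass;
- (3.2) holds with an extra error $\mathfrak n\int\chi$ for $w=\chi(w_1-w_2)$, whenever $\chi$ is standard at a scale in $[R/\Lambda,\ell^CR]$, $|w_i|\le\ell^CR^2$ and $D^2w_i\ge-CI$.

Let $c(\nu)=\mathbb E\,\mathcal V(I,\nu)/|\mathbb T|$ on the cubic torus of side $R\exp\{(\log R)^{1/5}\}$. Put
$$c=c(\mu),\qquad\kappa=\tfrac3{16}c,\qquad R_\nu=(c/\nu)^{1/4},\qquad\bar\zeta=(\mu+\kappa\Delta^2)^{-1}\mathsf P_{h/\Lambda}\xi .$$
The size of $\bar\zeta$ is $R_\mu^2/c$.

**Theorem 3.1.**

1. *As $\mu\downarrow0$, $\ c(\mu)^2\sim\log(1/\mu)/(6\pi^2)$.*
2. *There is $\alpha'>0$ with the following property. On the cubic torus of side $\Lambda^2h$, with probability tending to one, every approximate solution $u$ on $\mathbb B(0,\Lambda h)$ with mass $\mu$ and field $I$ satisfies*
$$R_\mu^{-2}|u-\bar\zeta|+R_\mu^{-1}|\nabla(u-\bar\zeta)|\le\ell^{-\alpha'}/c\qquad\text{on }\mathbb B(0,p_0R_\mu).$$

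## Appendix A. Preliminaries

Suppose $D^2v\ge-2I$. Put $V=v*\varphi_s$ and $m_s=(\Delta v+10)*\theta_s$. Then
$$s^{-2}|v-V|+s^{-1}|\nabla(v-V)|+|D^2V|+s|D^3V|\le Cm_s .\tag{A.1}$$
To see this, note that a convex $f\ge f(x)=0$ satisfies $\sup_{\mathbb B(x,2s)}f\le Cs^{-2}\Delta f(\mathbb B(x,4s))$. This holds because $f$ is subharmonic and $r^{-3}\Delta f(\mathbb B(x,r))$ is nondecreasing. If also $|v|\le a$, then
$$|\nabla v|\le C\sqrt a,\qquad m_s\le C(1+\sqrt a/s),\qquad\int\chi m_s\le C(1+a/\rho^2)\int\chi$$
for weights at scale $\rho\ge Cs$. The product $\chi m_s$ is a weight at scale $s$.

Bernstein's inequality states that
$$\mathbb P\big(|\langle\xi,k\rangle|>C(\sqrt t\,\|k\|_2+t\|k\|_\infty)\big)\le2e^{-t}.\tag{A.2}$$
We bound suprema of convolutions by applying it on a grid. For a kernel that is smooth at scale $r$, the mesh $r/\Lambda$ suffices.

**Lemma A.1.** *W.o.p., for every weight $\chi$ at a scale $\rho\in[1,CL]$, and every $w$ with $|w|\le\rho^2\chi$ and $D^2w\ge-\chi I$, we have $|\langle\xi,w\rangle|\le\ell^C\int\chi$. The same holds for a Poisson or i.i.d. design of bounded intensity on a region of polynomial size.*

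*Proof.* Since $\int\Delta w=0$, we have $\int|\Delta w|\le8\int\chi$. Write $\varphi_s-\varphi_{2s}=\Delta k_s$, where $k_s=s^{-2}k(\cdot/s)$ and $k$ is smooth with compact support. W.o.p., at all points and all dyadic $s$,
$$|k_s*\xi|+s^2|\varphi_s*\xi|+|\xi|(\mathbb B(\cdot,1))\le\ell^C .$$
Split $w$ into $w-w*\varphi_1$, the dyadic differences, and $w*\varphi_r$ with $r\asymp\rho$. By the argument for (A.1), the first piece is at most $C\int_{\mathbb B(\cdot,4)}(|\Delta w|+\chi)$. Each of the $O(\ell)$ pieces therefore contributes at most $\ell^C\int\chi$. ∎

**Lemma A.2.** *W.o.p., every solution satisfies $|v|\le\ell^CR^2$ and $|\nabla v|\le\ell^CR$. For weights at scales at least $\ell^CR$, it also satisfies $\int\chi\operatorname{tr}S\le\ell^C\int\chi$.*

*Proof.* Let $a=\sup|v|$. The mean of $v$ is $\xi(\mathbb T)/(\nu|\mathbb T|)$ and its oscillation is at most $CL^2$, so $a\le CL^2$. For a weight at scale $C\sqrt a$ we have $|E_v|\le\chi/4$. Then (3.2) with $w=-\chi v$ and $B=-\chi I/4$ gives
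$$\nu\int\chi v^2+\frac14\int\chi\operatorname{tr}S\le\langle\xi,\chi v\rangle\le\ell^C\int\chi .$$
Centre $\chi$ at a maximum of $|v|$. The Lipschitz bound gives $\int\chi v^2\ge a^2\int\chi/C$, so $\nu a^2\le\ell^C$. The same display bounds the stress. ∎

By Lemmas A.1 and A.2, for weights $\chi$ at scales at least $\Lambda^2R$,
$$\mathcal W(\chi)=\mathcal W(\chi*\theta_{\Lambda R})+\mathfrak n\int\chi .\tag{A.3}$$
Indeed, $\eta=\Lambda(\chi-\chi*\theta_{\Lambda R})$ satisfies $R^j|D^j\eta|\le C\chi$ for $j\le2$. We can therefore apply Lemma A.1 to $(\eta+C\chi)v$ and to $\chi v$.

**Lemma A.3.** *W.o.p., two solutions with the same mass and fields $T,T'$ satisfy*
$$\mathcal W'(\chi)\le\mathcal W(\chi)+\int\chi S:(T'-T)+\mathfrak n\int\chi$$
*for weights at scales $s\ge\Lambda R$. If $\chi$ is standard, the solutions may live on different tori, and the noises need agree only within distance $\ell^2s$ of the centre.*

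*Proof.* Use (3.2) with $w=\chi(v'-v)$ and $B=\chi(T'-T+\ell^C\Lambda^{-1}I)$. By concavity, the left side is at least $\mathcal W'(\chi)-\mathcal W(\chi)$. ∎

**Lemma A.4.** *Let $\omega_\nu(M)=F(M)\,c(\nu F(M))$.*

1. *On any torus, $\mathbb E\,\mathcal V(M,\nu)/|\mathbb T|=\omega_\nu(M)+\mathfrak n$ for constant fields $M$.*
2. *Let $L\ge\Lambda^5R$. W.o.p., $\mathcal W(\chi)=\int\chi\,(\omega_\nu(T)+\mathfrak n)$ for all fields with $|\nabla T|\le\ell^C/(\Lambda^4R)$ and all weights at scales at least $\Lambda^4R$.*

*Proof.* By stationarity and Lemma A.3, the mean energy per unit volume is independent of the torus up to $\mathfrak n$. Put $A=F(M)^{1/2}M^{-1/2}$, so that $\det A=1$. The substitution
$$v(Ax)=F(M)\tilde v(x)\tag{A.4}$$
preserves the Poisson law. It turns the field $M$ into $I$ and the mass into $\nu F(M)$, and it divides the energy by $F(M)$. This proves (1).

For (2), first take $T=M$ constant, and let $s=\Lambda R$. By Lemma A.3, $\mathcal W(\theta_s(\cdot-y))$ is w.o.p. within $\mathfrak n$ of its conditional expectation given the noise in $\mathbb B(y,\ell^2s)$. The latter may be truncated at $\ell^C$. These variables are independent on a grid of spacing $4\ell^2s$. Apply Hoeffding's inequality and average over translates of the grid. W.o.p., the average over any cube of side $\Lambda s$ is then $\omega_\nu(M)+\mathfrak n$. With (A.3), this proves the claim for weights at scale $\Lambda^3R$. Lemma A.3 extends it from a net of matrices $M$ to all the stated fields. ∎

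The next lemma says that the force fluctuates no more than white noise.

**Lemma A.5.** *For a constant field, a deterministic $\psi\in L^2(\mathbb T)$ and $2\le q\le\ell$,*
$$\big(\mathbb E|\langle\phi,\psi\rangle|^q\big)^{1/q}\le C\sqrt q\,\|\psi\|_2 .$$

*Proof.* Let $\|\psi\|_2=1$. Let $v^\psi$ and $\mathcal V^\psi$ correspond to the noise $\xi+\psi$. Put $\Phi=\nu(\mathcal V^\psi-\mathcal V)$ and $g=\nu(v^\psi-v)$. Strong concavity gives $\|g\|_2\le1$ and $0\le\Phi-\langle\phi,\psi\rangle\le1/2$.

Condition on the number of points. Since $\int\phi=\xi(\mathbb T)$, stationarity shows that $\langle\phi,\psi\rangle$ has conditional mean zero. Let $\Phi^{(i)}$ be obtained by resampling $(x_i,\xi_i)$, and let $\mathbb E'$ average over the new variables. Theorem 2 of [4] gives
$$\|\Phi-\mathbb E\Phi\|_q\le C\sqrt q\,\Big\|\mathbb E'\sum_i(\Phi-\Phi^{(i)})^2\Big\|_{q/2}^{1/2}.$$

Put $\beta_i=|\xi_i|+|\xi_i'|$ and $D=\|v^{(i)}-v\|_\infty$. Strong concavity gives $\nu\|v^{(i)}-v\|_2^2\le\beta_iD$. Both functions are $CL$-Lipschitz, so $D\le(1+\beta_i)h^{8/5+o(1)}$. The same holds for $v^\psi$. The change in either optimal value differs from its linearization by at most $\beta_iD$. Therefore
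$$|\Phi^{(i)}-\Phi|\le|\xi_ig(x_i)|+|\xi_i'g(x_i')|+(1+\beta_i)^2h^{-12/5+o(1)}.$$
There are $h^{4+o(1)}$ points, so the last term contributes $o(1)$ to the sum of squares. The middle term contributes $O(1)$ after applying $\mathbb E'$.

For the first term, partition $\mathbb T$ into cells $Q$ of side about $h^{1/2}$. The variable $\max_Q|Q|^{-1}\sum_{x_i\in Q}\xi_i^2$ has bounded $L^q$ norm. Since $g$ is $h^{-3+o(1)}$-Lipschitz, $\sum_Q|Q|\sup_Qg^2\le2+o(1)$. This completes the proof. ∎

**Lemma A.6.** *For $\nu\le\nu'$,*
$$-\mathfrak n\le c(\nu)-c(\nu')\le C\log(\nu'/\nu)+\mathfrak n .$$
*Moreover $\ell^{1/3}\le c\le\ell^C$ for small $\mu$. In particular $c(\nu)\asymp c$ for all masses under consideration.*

*Proof.* Semiconvexity gives
$$2v*\varphi_R-v*\varphi_{2R}-CR^2\le v\le v*\varphi_R+CR^2 .$$
By Lemma A.5, $\nu\,\mathbb Ev(0)^2\le C$. The first claim follows from $\partial_\nu\mathcal V=-\frac12\int v^2$ on a common torus. Lemmas A.1 and A.2 give $c\le\ell^C$.

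For the lower bound, take $L=\Lambda^{10}h$, $s=\Lambda^4h$ and $\psi=\ell^{-2/5}s^4\varphi_s*\xi$. With probability $1-\mathfrak n$, we have $|D^2\psi|\le p_0\ell^{-2/5}$. Let $v$ be the solution with field $I+D^2\psi$ and mass $\mu/2$. Since $\int\Delta\psi=0$, Lemma A.4 shows that its energy per unit volume is at least $c(1-Cp_0^2\ell^{-4/5})-\mathfrak n$.

The function $v+\psi$ is feasible for the field $I$. With mass $\Lambda^{-20}\mu$, the penalty on $\psi$ is $\mathfrak n$ per unit volume. Also $\mathbb E\langle\xi,\psi\rangle_{\mathbb T}=\varphi(0)\ell^{-2/5}|\mathbb T|$. Hence
$$c(\Lambda^{-20}\mu)\ge c(\mu)(1-Cp_0^2\ell^{-4/5})+\varphi(0)\ell^{-2/5}-\mathfrak n .$$
While $c\le4\ell^{1/3}$, each such step gains at least $\ell^{-2/5}/C$. There are of order $\ell/(\log\ell)^2$ steps between the scales $\sqrt h$ and $h$. So the level $2\ell^{1/3}$ is reached, and near monotonicity finishes the proof. ∎

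We will represent forces by traceless matrix potentials. Put
$$\mathcal P_{r,s}=\frac{16}3\int_r^st^3\mathring D^2\mathsf P_t\,dt,\qquad\text{so that}\qquad\operatorname{div}^2\mathcal P_{r,s}=\mathsf P_r-\mathsf P_s .\tag{A.5}$$
Its kernel has $L^2$ norm at most $C(1+\log(s/r))^{1/2}$. For a solution on a torus with $L\ge\Lambda^{10}R$, define
$$\widetilde P=\mathcal P_{\Lambda^{-13}R,\,\Lambda^7R}\,\phi,\qquad P=\widetilde P-\widetilde P*\varphi_{\Lambda^6R}.$$
We call $P$ the *potential* of the solution. Lemma A.2 and the identity $\phi=\xi+\operatorname{div}^2S$ give, w.o.p.,
$$|\widetilde P|+\Lambda^{-13}R|\nabla\widetilde P|\le\ell^C,\qquad|\phi-\operatorname{div}^2\widetilde P|\le\mathfrak n\,(\Lambda^6R)^{-2}.\tag{A.6}$$
For the second bound, use the Lipschitz constant of $\phi$ on $\phi-\mathsf P_{\Lambda^{-13}R}\phi$, and the stress bound on $\mathsf P_{\Lambda^7R}\phi$.

## Appendix B. An energy estimate

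This appendix is deterministic on the w.o.p. events above. Here $c$ may be any of the comparable numbers $c(\nu)$.

### B.1. Statement

Fix a mass $\nu$, a ball $\mathcal B$, an integer $J\ge1$ and a scale $\varrho_1\le R/\Lambda^2$. Put
$$N=\lceil(\log\ell)^2\rceil,\qquad\varrho_{k+1}=\Lambda^{-30(J+1)}\varrho_k,\qquad r_*=\varrho_{N+1},\qquad R_{kj}=\Lambda^{-30j}\varrho_k ,$$
for $k\le N$ and $j\le J$. We call $(k,j)$ a *level*. Let $q=\log(\Lambda R/\varrho_1)$ and $p\ge\log(\Lambda R/r_*)$.

We are given $\epsilon\ge\ell^{-C}$ and matrix functions $Z,Y,\Sigma$ on $\mathcal B$ such that
$$|Z|\le\tfrac1{20},\qquad|Y|\le\epsilon,\qquad|\nabla Y|\le\frac C{\Lambda\varrho_1},\qquad|\Sigma|\le\ell^C .$$
We assume that
$$\gamma:=\mathsf P_{r_*}\xi+\operatorname{div}^2\Sigma\quad\text{satisfies}\quad|\gamma|\le\ell^CR^{-2}.$$

At each level, and for each constant matrix $|X|\le1/10$, the *reference* $(v_X,S_X)$ is a solution with mass $R_{kj}^{-4}$ whose field is $I+Z+X$ on $\mathcal B$. We write $\phi_X,\mathcal W_X,P_X$ for its force, energy and potential. Our hypothesis is that, for all weights $\vartheta$ at scales at least $\Lambda^5R_{kj}$,
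$$\Big|\mathcal W_{X'}(\vartheta)-\mathcal W_X(\vartheta)-\int\vartheta\,\big(\Sigma+c'I-\tfrac c4\mathring X\big):(X'-X)\Big|\le Cc\big\{|X'-X|^2+(|X|^2+\epsilon)|X'-X|+\epsilon^2\big\}\int\vartheta .\tag{R}$$
The constant $c'=O(\ell^C)$ may depend on the level. Let $\mathcal N$ be a $\Lambda^{-1}$-net of $\{|X|\le1/20\}$, and put $t_{kj}=\max_{X\in\mathcal N}|P_X|$.

**Proposition B.1.** *There is an absolute constant $C_1$ with the following property. Suppose (R) holds, $\epsilon\le p^{-C_1}$, and $t_{kj}\le cp^{-C_1}$ on $\mathcal B$. Let $(v,S)$ be an approximate solution on $\mathcal B$ with mass $\nu$, field $I+Z+Y$ and force $\gamma+\nu v$.*

*Then $|v|\le R_\nu^2$ at points farther than $\Lambda^{1/2}R$ from $\partial\mathcal B$. For standard weights at scale $q^3R_\nu$ centred at such points,*
$$\nu\int\chi v^2\le Cg(\chi),\qquad g(\chi):=p^Cc\epsilon^2\int\chi+\frac1{cJ^2}\sum_{k,j}2^{-k}\int\chi\,t_{kj}^2 .\tag{B.1}$$
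*If all $c'=0$, then for $|B'|\le1$ with $|\nabla B'|\le C/(\Lambda\varrho_1)$,*
$$\Big|\int\chi(S-\Sigma):B'\Big|\le C\Big(c\,g(\chi)\int\chi\Big)^{1/2}.\tag{B.2}$$

### B.2. The inequality at one level

Suppose $|v|\le a\le\ell^CR^2$ near the centre of $\chi$. Let $\chi$ be standard at a scale $\rho$ with
$$q^3\max(R_\nu,\sqrt a)\le\rho\le\ell^CR.\tag{B.3}$$
Define
$$B_k=D^2v*\theta_{\varrho_k},\qquad\mathcal H_k=\int\chi\,\frac{|\mathring B_k|^2}{10+\operatorname{tr}B_k}.$$
Since $B_k\ge-2I$, the denominator is comparable to $1+|B_k|$. In the rest of this appendix, equalities and inequalities between integrals hold up to $\mathfrak n\int\chi$. This error is smaller than $c\epsilon^2\int\chi$.

**Lemma B.2.** *There is an absolute constant $\eta>0$ such that the following holds. Let $|B_0|\le1/100$ and $|\nabla B_0|\le C/(\Lambda\varrho_1)$. At each level,*
$$\nu\int\chi v^2+\eta c\,\mathcal H_k+\int\chi(\Sigma+c'I-S):B_0\le Cc\int\chi\Big(\epsilon^2+\epsilon|B_{k+1}|+|B_0|^2+\frac{|E_v|^2}{\chi^2}\Big)+\int\chi P_{kj}:\mathring B_{k+1}.\tag{B.4}$$
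*Here $P_{kj}$ is traceless, $|P_{kj}|\le t_{kj}$, and $\int\chi P_{kj}:P_{kj'}=\mathfrak n\int\chi$ for $j\ne j'$.*

*Proof.* Adding $c'I$ to $\Sigma$ does not change $\gamma$, so we may take $c'=0$. A measurable map $X(\cdot)$ with values in $\mathcal N$ defines a partition of unity
$$\theta^X=\mathbf 1_{\{X(\cdot)=X\}}*\theta_{\varrho_k},\qquad X\in\mathcal N .$$
The products $\chi\theta^X$ are weights at scale $\varrho_k$.

**Step 1: a competitor.** Let $s_0=\Lambda\varrho_1$ and
$$A=Y+B_0-\frac{E_{v*\varphi_{s_0}}}\chi-\Big(\frac{Cs_0}\rho\,m_{s_0}+\Lambda^{-1/2}\Big)I .$$
By (A.1) and (B.3), we have $|A|\le1/20$, $|\nabla A|\le C/s_0$, and
$$A\le Y+B_0-E_v/\chi-\Lambda^{-1/2}I .$$
The difference between $A$ and $Y+B_0-E_v/\chi$ is bounded, and its integral against $\chi$ is $\mathfrak n\int\chi$.

Let $X(y)$ be a net point nearest to $A(y)$, and put $v'=\sum_X\theta^Xv_X$. Lemma A.2 gives
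$$D^2(\chi v')\ge-\chi\big(I+Z+A+\ell^C\Lambda^{-1}I\big).$$
So (3.2) applies to $v$ with $w=\chi(v'-v)$ and $B=\chi B_0$. Since $|\gamma+\nu v|\,|v'|=\mathfrak n$, it gives
$$\nu\int\chi v^2+\langle\xi,\chi v'\rangle-\langle\xi-\gamma,\chi v\rangle\le\int\chi S:B_0 .\tag{B.5}$$
We have $\langle\xi,\chi v'\rangle\ge\sum_X\mathcal W_X(\chi\theta^X)$. Thus (R) gives
$$\langle\xi,\chi v'\rangle\ge\mathcal W_0(\chi)+\int\chi\Sigma:(Y+B_0)-\int\Sigma:E_v-Cc\int\chi\Big(\epsilon^2+|B_0|^2+\frac{|E_v|^2}{\chi^2}\Big).\tag{B.6}$$
It remains to bound $\langle\xi-\gamma,\chi v\rangle$ from above.

**Step 2: the stress of a reference.** Combine Lemma A.3 with (R), taking $|X'-X|=\epsilon$ in all directions. For weights $\vartheta$ at scale $\Lambda^5R_{kj}$ we obtain
$$\Big|\int\vartheta\big(S_X-\Sigma+\tfrac c4\mathring X\big)\Big|\le Cc(|X|^2+\epsilon)\int\vartheta .\tag{B.7}$$

**Step 3: the upper bound.** Put $s=\Lambda^6R_{kj}$, $V=v*\varphi_s$ and $w_0=v-V$. By (A.1), $|D^3(\chi V)|\le\ell^C\chi m_s/s$. The operator $\mathsf P_{r_*}$ preserves quadratics. Hence Lemma A.1, applied at scale $r_*$ to $\chi V-\mathsf P_{r_*}(\chi V)$, shows that $\langle\xi-\mathsf P_{r_*}\xi,\chi V\rangle$ is negligible. So are $\langle\gamma,\chi w_0\rangle$ and $\int\Sigma:E_{w_0}$, by (A.1). Consequently
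$$\langle\xi-\gamma,\chi v\rangle=\langle\xi,\chi w_0\rangle-\int\chi\Sigma:D^2V-\int\Sigma:E_v .\tag{B.8}$$

Now take a new partition. Let $X(y)$ be a net point nearest to $\eta_1\mathring B_k(y)/(10+\operatorname{tr}B_k(y))$, where $\eta_1$ is a small absolute constant. Fix $X$ and write $\vartheta=\chi\theta^X$. Apply (3.2) to the reference $v_X$, with
$$w=\vartheta(w_0-v_X),\qquad B=\vartheta\big(Y+D^2V-X+\ell^C\Lambda^{-1}m_sI\big).$$
This pair is admissible because $D^2v\ge-(I+Z+Y)$. The last term of $B$ dominates the terms containing derivatives of $\vartheta$, and its cost is negligible by Lemma A.2. Since $\langle\xi-\phi_X,\vartheta v_X\rangle\le\mathcal W_X(\vartheta)$, we get
$$\langle\xi,\vartheta w_0\rangle\le\mathcal W_X(\vartheta)+\int\vartheta S_X:(Y+D^2V-X)+\langle\phi_X,\vartheta w_0\rangle+\mathfrak n\int\vartheta m_s .$$

The function $\vartheta(Y+D^2V-X)$ has gradient at most $C\vartheta m_s/s$, so (B.7) applies to the stress term. Together with (R), the first two terms on the right are at most
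$$\mathcal W_0(\vartheta)+\int\vartheta\Big\{\Sigma:(Y+D^2V)-\frac c4\mathring X:D^2V+Cc|X|^2(10+\Delta V)+Cc\big(\epsilon^2+\epsilon|D^2V|\big)\Big\}.$$
Sum over $X$, and move the convolution with $\theta_{\varrho_k}$ from $\theta^X$ onto $D^2V$. The two terms containing $X$ become $c(-\eta_1/4+C\eta_1^2)\mathcal H_k\le-\eta c\mathcal H_k$. Also $\int\chi|D^2V|\le C\int\chi|B_{k+1}|$. By (B.8),
$$\langle\xi-\gamma,\chi v\rangle\le\mathcal W_0(\chi)+\int\chi\Sigma:Y-\int\Sigma:E_v-\eta c\mathcal H_k+Cc\int\chi(\epsilon^2+\epsilon|B_{k+1}|)+\sum_X\langle\phi_X,\chi\theta^Xw_0\rangle .\tag{B.9}$$

**Step 4: the forces.** Use (A.6) and integrate by parts twice. Terms with a derivative on $\chi\theta^X$ carry a factor $s/\varrho_k$. Hence the last sum in (B.9) equals
$$\sum_X\int\chi\theta^X\widetilde P_X:(D^2v-D^2v*\varphi_s)=\int\chi P_{kj}:D^2v,\qquad P_{kj}:=\sum_X\theta^XP_X .$$
We have $|\nabla P_{kj}|\le\ell^C\Lambda^{13}/R_{kj}$, and $P_{kj}$ is traceless. So $D^2v$ may be replaced by $\mathring B_{k+1}$.

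If $j'>j$, then $\chi\theta^XP_{kj}$ is constant up to negligible errors on the scale $\Lambda^6R_{kj'}$. Each potential at level $(k,j')$ is a bounded function minus its mollification at that scale. This proves the orthogonality claim.

Finally, insert (B.6) and (B.9) in (B.5). The terms $\mathcal W_0(\chi)$, $\int\chi\Sigma:Y$ and $\int\Sigma:E_v$ cancel, and (B.4) follows. ∎

### B.3. Proof of Proposition B.1

Let $\mathrm h(t)=t^2/(1+t)$ and $\mathcal G_k=\int\chi\,\mathrm h(|B_k|)$. We first prove the Korn-type inequalities
$$\mathcal G_k\le Cp^4\mathcal H_k+C\rho^{-4}\int\chi v^2,\qquad\mathcal G_1\le Cq^4\mathcal H_1+C\rho^{-4}\int\chi v^2 .\tag{B.10}$$
We have $|B_k-\mathsf P_{\varrho_k/\Lambda}B_k|\le\mathfrak n(1+|B_k|)$. The identity $\Delta^2=\frac43\mathring D^2:\mathring D^2$ gives
$$\mathsf P_{\varrho_k/\Lambda}B_k=D^2\mathsf P_\rho(v*\theta_{\varrho_k})+\Gamma*\mathring B_k ,$$
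where $\int|\Gamma(x)|e^{C|x|/\rho}dx\le Cp$. By Jensen's inequality,
$$\mathcal G_k\le Cp^2\int\chi\,\mathrm h(|\mathring B_k|)+C\rho^{-4}\int\chi v^2 .$$
For $\lambda\ge1$, distinguishing whether $|\mathring B|\le|B|/\lambda$ gives
$$\mathrm h(|\mathring B|)\le\frac{\mathrm h(|B|)}\lambda+\frac{\lambda|\mathring B|^2}{1+|B|}.$$
Take $\lambda=2Cp^2$ and absorb the first term. For $k=1$ the same proof works with $q$ in place of $p$.

Average (B.4) over $j$, and let $\bar P_k=J^{-1}\sum_jP_{kj}$. By orthogonality,
$$\int\chi|\bar P_k|^2\le J^{-2}\sum_j\int\chi t_{kj}^2 .\tag{B.11}$$
Distinguishing whether $|B|\le1$ gives
$$\epsilon|B|\le p^5\epsilon^2+2p^{-5}\mathrm h(|B|),\qquad\bar P_k:\mathring B\le\frac{\eta c}8\,\frac{|\mathring B|^2}{10+\operatorname{tr}B}+\frac Cc|\bar P_k|^2+2|\bar P_k|\,\mathrm h(|B|).$$
By (B.10) and the bound $|\bar P_k|\le cp^{-C_1}$, the terms with $B_{k+1}$ in the averaged inequality are at most
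$$\frac{\eta c}4\mathcal H_{k+1}+c\rho^{-4}\int\chi v^2+Cp^5c\epsilon^2\int\chi+\frac Cc\int\chi|\bar P_k|^2 .$$
Multiply the $k$-th inequality by $2^{-k}$ and sum, taking $B_0=0$ for $k\ge2$. The terms $\mathcal H_{k+1}$ are absorbed on the left, and $2^{-N}\mathcal H_{N+1}$ is negligible. We obtain
$$\nu\int\chi v^2+\eta c\mathcal H_1+\int\chi(\Sigma-S):B_0\le Cc\int\chi\Big(|B_0|^2+\frac{|E_v|^2}{\chi^2}+\frac{v^2}{\rho^4}\Big)+Cg(\chi),\tag{B.12}$$
where $B_0=0$ unless all $c'=0$.

To control $E_v$, put $v_1=v*\theta_{\varrho_1}$. The difference $\nabla(v-v_1)$ is at most $\ell^CR$ pointwise and at most $\ell^C\varrho_1$ on average, so it is negligible. Integration by parts gives
$$\int\chi|\nabla v_1|^2\le C\rho^{-2}\int\chi v_1^2+C\Big(\mathcal G_1\int\chi v_1^2\Big)^{1/2}+Ca\,\mathcal G_1 .$$
By (B.3) and (B.10),
$$\int\frac{|E_v|^2}\chi\le Cq^{-1}\mathcal H_1+Cq^5\rho^{-4}\int\chi v^2 .$$
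Since $c\rho^{-4}\le q^{-12}\nu$, these terms are absorbed in (B.12). This gives (B.1) for every $\rho$ satisfying (B.3). Choosing $B_0$ to be a suitable multiple of $B'$ gives (B.2).

It remains to show that we may take $a=R_\nu^2$. Suppose $|v|\le a$ on a ball, with $R_\nu^2\le a\le\ell^CR^2$. Suppose also that $|v(z)|>a/2$ at a point $z$ farther than $\ell^CR$ from its boundary. Apply (B.1) at $z$ with $\rho=q^3\sqrt a$. The Lipschitz bound gives $\int\chi v^2\ge a^4/C$, so
$$\nu a^4\le Cq^{12}p^{C-2C_1}c\,a^2 .$$
For large $C_1$ this contradicts $a^2\ge c/\nu$. Thus the bound $a$ is halved on a slightly smaller ball. After $O(\log\ell)$ steps we reach $|v|\le R_\nu^2$. ∎

## Appendix C. Proof of Theorem 3.1

We apply Proposition B.1 three times. First note a simple case of (R). Suppose $|\nabla Z|\le\ell^C/\varrho_1$, and the masses of the references are within a factor $e^{Cp}$ of the mass defining $c$. Lemmas A.4 and A.6 and (1.2) then give (R), with $c'=0$, provided that
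$$\epsilon\ge p/c+\sup|Z|^2\qquad\text{and}\qquad\big|\Sigma-\tfrac c4(I-\mathring Z)\big|\le Cc\epsilon .\tag{C.1}$$

### C.1. Bounds for nearly constant fields

**Proposition C.1.** *There is an absolute $\alpha_0>0$ with the following property. Fix $p\in[p_0,\ell^{\alpha_0}]$, a point $y$ and a mass $\nu$, with $L\ge\Lambda^{10}R$. Put $\mathcal B=\mathbb B(y,e^pR)$. With probability at least $1-e^{-p^2}$, the following holds simultaneously for all solutions with mass $\nu$ whose field on $\mathcal B$ has the form $T+D^2\psi$, where*
$$|\psi|\le\ell^CR^2/\Lambda^2,\qquad|\nabla T|\le e^p/R,\qquad|T-M|\le p^3/c$$
*for some constant matrix $M$ with $|M-I|\le1/5$.*

*Let $\chi$ be standard at a scale in $[R_\nu,\Lambda^7R]$, with centre in $\mathbb B(y,e^pR/2)$. Let $|B'|\le1$ and $|\nabla B'|\le e^p/R$. Then*
$$\nu\int\chi v^2\le\frac{p^C}c\int\chi,\qquad\Big|\int\chi\big(S-c(\nu)\partial F(M)\big):B'\Big|\le p^C\int\chi .\tag{C.2}$$
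*Moreover, $|P|\le p^C$ on $\mathbb B(y,e^pR/4)$.*

*Proof.* The function $v+\psi$ is an approximate solution with field $T$. It suffices to treat $M$ in a $\Lambda^{-1}$-net. By the substitution (A.4), we may then assume $M=I$.

Use Proposition B.1 with $c(\nu)$ in place of $c$, with $3p$ in place of $p$, and with
$$J=1,\quad\varrho_1=e^{-p}R/\Lambda^2,\quad Z=0,\quad Y=T-I,\quad\Sigma=\tfrac14c(\nu)I-\mathcal P_{r_*,\Lambda R}\,\xi,\quad\epsilon=p^4/c .$$
Then $\gamma=\mathsf P_{\Lambda R}\xi$ is at most $\mathfrak nR^{-2}$, so adding it to the force is harmless.

The references have constant fields. Apply (A.2) and Lemma A.5 with exponent $2p^2$, and take a union bound over $e^{Cp}$ grid points, levels and matrices. With the stated probability, both $|\mathcal P_{r_*,\Lambda R}\xi|$ and all $t_{kj}$ are at most $p^2$ on $\mathcal B$. Hence (C.1) holds. The smallness hypotheses hold if $\alpha_0$ is small, because $c\ge\ell^{1/3}$.

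Now $g(\chi)\le p^Cc^{-1}\int\chi$, and (C.2) follows at the scale $q^3R_\nu$. Smaller weights are dominated by these, at the cost of a factor $p^C$. Larger weights are handled by a partition of unity.

The potential is an integral, against $dt/t$, of convolutions of $\phi$ with kernels $t^{-2}k(\cdot/t)$. For $t\le R_\nu$, the Cauchy–Schwarz inequality and the first bound in (C.2) give $p^C$. For $t\ge R_\nu$, use $\phi=\xi+\operatorname{div}^2S$, the bound (A.2), and the second bound in (C.2). The range of $\log t$ has length $O(\log\Lambda)$. ∎

### C.2. References centred at the linear solution

Let $\mathbb T$ have side comparable to $\Lambda^2h$. Fix a small absolute $\alpha>0$. In the setting of Section B.1, take
$$\nu=\mu,\qquad J=\lceil\ell^\alpha\rceil,\qquad p=\ell^{2\alpha},\qquad\varrho_1=h/\Lambda^2,\qquad Y=0,$$
$$\zeta=(\mu+\kappa\Delta^2)^{-1}\mathsf P_{r_*}\xi,\qquad Z=D^2\zeta,\qquad\Sigma=\tfrac c4(I-\mathring Z).$$
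Since $\operatorname{div}^2\Sigma=-\kappa\Delta^2\zeta$, we have $\gamma=\mu\zeta$.

The representation $(1+\Delta^2)^{-1}=\int_0^\infty e^{-t}e^{-t\Delta^2}dt$ shows that $Z=\mathcal K*\xi$, where
$$|D^i\mathcal K(x)|\le Cc^{-1}(|x|+r_*)^{-2-i}e^{-|x|/(CR_\mu)},\qquad i=0,1.\tag{C.3}$$
By (A.2), $|Z|\le p^2/c$ on $\mathbb T$ with probability $1-\mathfrak n$. The same holds for the variants of $Z$ used below. We truncate all of them at $1/20$, so that the problems are always defined. By Lemmas A.1 and A.2, this affects mean energies only by $\mathfrak n$.

**Proposition C.2.** *With probability $1-\mathfrak n$, hypothesis (R) holds at all levels with $\epsilon=p^Cc^{-4/3}$.*

*Proof.* Fix a level. Write $\nu'$ for its mass and $s_i=\Lambda^iR_{kj}$. Let $\mathcal K^0$ be $\mathcal K$ multiplied by a radial cut-off that equals one for $|x|\le s_2-s_1$, vanishes for $|x|\ge s_2$, and is linear in between. Put $Z^0=\mathcal K^0*\xi$, and define
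$$\omega(M)=\mathbb E\,\mathcal V(M+Z^0,\nu')/|\mathbb T|,\qquad|M-I|\le1/5 .$$

**Step 1: the mean energy.** We claim that $\omega(I)=c+O(p^C)$ and
$$\big|\omega(M')-\omega(M)-\omega(I)\big(F(M')-F(M)\big)\big|\le p^Cc^{-1}|M'-M|^{1/2}+\mathfrak n .\tag{C.4}$$
The first claim follows from monotonicity in the field, the bound on $Z^0$, and Lemmas A.4 and A.6.

For the second, apply (A.4). It gives $\omega(M)=F(M)\,e(M)+\mathfrak n$, where $e(M)$ is the mean energy per unit volume for the mass $\nu'F(M)$ and the field $I+\mathcal K_M*\xi$, with
$$\mathcal K_M(x)=F(M)^{-1}A\,\mathcal K^0(Ax)\,A .$$
By Lemma A.3, we may compute $e(M)$ on $\mathbb T$ itself.

By (C.3), $\|\mathcal K_M-\mathcal K_{M'}\|_2\le Cp\,c^{-1}|M-M'|^{1/2}+\mathfrak n$. The square root comes from the shell where the two cut-offs differ. So, with probability $1-\mathfrak n$, the corresponding fields $T,T'$ satisfy
$$\sup|T'-T|\le p^Cc^{-1}|M-M'|^{1/2}+\mathfrak n .$$
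Apply Proposition C.1 with a ball that covers $\mathbb T$. At a fixed mass $\nu''\asymp\nu'$, concavity and (C.2) give
$$\mathcal V(T')-\mathcal V(T)\le\int_{\mathbb T}S:(T'-T)\le\frac{c(\nu'')}4\int_{\mathbb T}\operatorname{tr}(T'-T)+\big(p^C\sup|T'-T|+\mathfrak n\big)|\mathbb T| .$$
The trace term has mean zero, and the roles of $T$ and $T'$ can be exchanged. The first bound in (C.2) shows that changing the mass costs at most $p^Cc^{-1}|M-M'|$ per unit volume. Hence
$$|e(M)-e(M')|\le p^Cc^{-1}|M-M'|^{1/2}+\mathfrak n,$$
and (C.4) follows.

**Step 2: a law of large numbers.** Let $D_y=\mathbb B(y,s_2+5\ell^2s_1)$. Let $Z_y$ be the contribution to $Z(y)$ of the noise outside $D_y$. By (A.2) and (C.3), w.o.p.,
$$Z=Z^0+Z_y+\mathfrak n\qquad\text{on }\mathbb B(y,2\ell^2s_1).$$
On this ball, $Z^0$ depends only on the noise in $D_y$. As in Lemma A.4, it follows from Lemma A.3 that
$$\mathcal W_X(\theta_{s_1}(\cdot-y))=U_y(I+X+Z_y)+\mathfrak n .$$
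Here $U_y(M)$ is a conditional expectation of the local energy for the field $M+Z^0$, and it depends only on the noise in $D_y$. It is bounded by $\ell^C$, has mean $\omega(M)+\mathfrak n$, and is $\ell^C$-Lipschitz in $M$ up to $\mathfrak n$.

Let $y$ range over a grid of spacing $s_3$ in a cube $Q$ of side $s_4$. Remove from each $Z_y$ the contribution of the other balls $D_{y'}$. This contribution has variance at most $C\sum_{y'}s_2^4|y-y'|^{-4}\le\ell^C\Lambda^{-4}$, so it is $\mathfrak n$ w.o.p. Conditionally on the noise outside all the balls, the resulting variables are independent.

Apply Hoeffding's inequality and average over translates of the grid. The average over $Q$ of $\mathcal W_X(\theta_{s_1}(\cdot-y))$ then equals that of $\omega(I+X+Z_y)$, up to $\mathfrak n$. By (A.2), the average of $Z^0$ over $Q$ is $\mathfrak n$, so the averages of $Z_y$ and $Z(y)$ agree up to $\mathfrak n$. Take a union bound over cubes and a net of matrices $X$, and use (A.3). For weights at scales at least $s_5$,
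$$\mathcal W_X(\vartheta)=\int\vartheta(y)\big(\omega(I+X+Z_y)+\mathfrak n\big)dy,\qquad\int\vartheta(y)\big(Z_y-Z(y)\big)dy=\mathfrak n\int\vartheta .$$

Insert (C.4), expand $F$ by (1.2), and use
$$p^Cc^{-2}|X'-X|^{1/2}\le|X'-X|^2+(p^Cc^{-2})^{4/3}.$$
This gives (R), with $c'=(\omega(I)-c)/4$. ∎

### C.3. Linearization in mean square, and proof of part (1)

We keep the setting of Section C.2 and bound the potentials in two ways.

First, apply Proposition C.1 with $p=\ell^{2\alpha}$. With probability $1-\mathfrak n$, all $t_{kj}\le p^C$ on $\mathbb T$. For small $\alpha$, the hypotheses of Proposition B.1 therefore hold.

Second, fix a level and a point $y$, and put $r=R_{kj}/\Lambda$. Write the field of a reference as $T+D^2\psi$, with
$$T=I+X+\mathsf P_rZ,\qquad\psi=\zeta-\mathsf P_r\zeta .$$
W.o.p., $|\psi|\le\ell^Cr^2$ and $|\nabla T|\le\ell^C/r$. For $|x-y|\le e^{p_0}R_{kj}$, the kernel of $T(x)-T(y)$ has $L^2$ norm at most $C\sqrt{p_0}/c$. So, with probability $1-\mathfrak n$, Proposition C.1 applies with parameter $p_0$ and $M=T(y)$. Using (A.6) on the exceptional event, we get
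$$\mathbb E\,t_{kj}(y)^2\le p_0^C .$$
This bound does not depend on $J$.

Let $u$ be an approximate solution with mass $\mu$ and field $I$. Then $u-\zeta$ has field $I+Z$ and force $\gamma+\mu(u-\zeta)$. Let $\chi$ be standard at scale $q^3R_\mu$ and centred at $0$; here $q\asymp(\log\ell)^2$. By Proposition B.1, with probability $1-\mathfrak n$,
$$\mu\int\chi(u-\zeta)^2\le Cg(\chi),\qquad\text{where}\qquad\frac{\mathbb E\,g(\chi)}{\int\chi}\le\frac{p^C}{c^{5/3}}+\frac{p_0^C}{cJ}\le\frac{p_0^C\ell^{-\alpha}}c .\tag{C.5}$$
The variable $g(\chi)$ does not depend on $u$.

Apply (C.5) to the periodic solution. By stationarity and Plancherel's identity,
$$\mu\,\mathbb Eu(0)^2\sim\mu\,\mathbb E\zeta(0)^2\sim\frac\mu{8\pi^2}\int_0^\infty\frac{k^3\,dk}{(\mu+\kappa k^4)^2}=\frac1{32\pi^2\kappa}=\frac1{6\pi^2c}.$$
Now integrate $\partial_\mu\mathcal V=-\frac12\int u^2$ over $[\mu,2\mu]$ on a common torus. With Lemma A.6, this gives
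$$c(\mu)-c(2\mu)\sim\frac{\log2}{12\pi^2c(\mu)},\qquad\text{hence}\qquad c(\mu)^2-c(2\mu)^2\to\frac{\log2}{6\pi^2}.$$
Summing over dyadic masses proves part (1). ∎

### C.4. Regularity, and proof of part (2)

We show that, with probability $1-\mathfrak n$, every $u$ as in part (2) decomposes on $\mathbb B(0,\Lambda h/2)$ as
$$u=U+v,\qquad|D^2U|\le p_0^C/c,\qquad h^{-2}|v|+h^{-1}|\nabla v|=\mathfrak n .\tag{C.6}$$

Extend $u$ by zero outside $\mathbb B(0,\Lambda h)$. For $\nu=2^i\mu\le\Lambda^4\mu$, define
$$U_\nu=(\nu-\mu)(\nu+\kappa\Delta^2)^{-1}u,\qquad v_\nu=u-U_\nu .$$
Then $U_\mu=0$, and
$$\mu u=\nu v_\nu-\kappa\Delta^2U_\nu,\qquad U_{2\nu}-U_\nu=\nu(2\nu+\kappa\Delta^2)^{-1}v_\nu .\tag{C.7}$$
We prove by induction on $i$ that
$$|v_\nu|\le\ell^CR^2,\qquad|D^2U_\nu|\le ip_0^{C_2}/c,\qquad|D^3U_\nu|\le C/R_\nu ,$$
for an absolute constant $C_2$, on balls whose radius decreases by $2\Lambda^{1/2}h$ at each step. The case $i=0$ holds by assumption.

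Assume the bounds for $\nu$. Apply Proposition B.1 to $v_\nu$ with $J=1$, $p=4p_0$, $Y=0$, and
$$\varrho_1=e^{-2p_0}h,\qquad Z=D^2U_\nu,\qquad\Sigma=\tfrac c4(I-\mathring Z)-\mathcal P_{r_*,\Lambda h}\,\xi,\qquad\epsilon=p_0^4/c .$$
By (C.7), $\gamma+\nu v_\nu=\mu u+\mathsf P_{\Lambda h}\xi$. This is the force of $u$ up to a negligible term. Condition (C.1) holds with probability $1-\mathfrak n$.

The fields of the references vary by $\mathfrak n$ on balls of radius $e^{p_0}R_{kj}$. Proposition C.1 is uniform over such fields, and $e^{Cp_0}$ of these balls cover the region. Hence $t_{kj}\le p_0^C$ on a single event of probability $1-\mathfrak n$, for all $u$ and $\nu$. We conclude that
$$|v_\nu|\le R_\nu^2,\qquad\int\chi v_\nu^2\le p_0^CR_\nu^8/c^2,$$
with an exponent $C$ that does not depend on $C_2$.

The kernel of $\nu(2\nu+\kappa\Delta^2)^{-1}$ has bounded $L^1$ norm. Its derivatives of order $j=2,3$ are at most $CR_\nu^{-4}|x|^{-j}e^{-|x|/(CR_\nu)}$. For $j=2$, use the supremum bound on $|x|\le R_\nu/\Lambda$ and the Cauchy–Schwarz inequality elsewhere. This gives $|D^2(U_{2\nu}-U_\nu)|\le p_0^C/c$. The other two bounds follow from $|v_\nu|\le R_\nu^2$. The induction is complete.

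At the last step $R_\nu\le\ell^Ch/\Lambda$, and semiconvexity gives $|\nabla v_\nu|\le CR_\nu$. This proves (C.6).

By (A.2), with probability $1-\mathfrak n$ we have $|\zeta-\bar\zeta|=\mathfrak nh^2$ and
$$|D^j\bar\zeta|\le p_0^CR_\mu^{2-j}/c\qquad\text{on }\mathbb B(0,\Lambda h),\quad j=0,1,2.\tag{C.8}$$
Put $w=U-\bar\zeta$. Then $|D^2w|\le p_0^C/c$. By (C.5) and Markov's inequality, with probability tending to one,
$$\|w\|_{L^2(\mathbb B(0,2p_0R_\mu))}\le\ell^{-\alpha/3}R_\mu^4/c .$$
On a ball of radius $r$, Taylor's formula gives
$$|w|+r|\nabla w|\le C\big(r^2\sup|D^2w|+r^{-2}\|w\|_2\big).$$
Taking $r=\ell^{-\alpha/12}R_\mu$ proves part (2), with $\alpha'=\alpha/13$. ∎

## Appendix D. Proof of results in Section 2

### D.1. The LSE is an approximate solution

Put
$$\lambda=\bigg(\frac{\sqrt{\det H_0}}{n\,p_X(x_0)}\bigg)^{1/4},\qquad x=x_0+\lambda H_0^{-1/2}y,\qquad\mu=\lambda^2/\sigma .$$
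Then $h^8\asymp n$, and the design points $y_i$ have intensity one at $y=0$. Subtract the tangent plane of $f_0$ at $x_0$ from $\widehat f_n$ and $f_0$, and divide by $\lambda^2$. Call the results $\widehat g$ and $g_0$. Then $D^2g_0(0)=I$, and $\widehat g$ maximizes
$$-\frac1{2\mu}\sum_i\big(\xi_i/\sigma-\mu(g-g_0)(y_i)\big)^2$$
over convex $g$.

Relax the constraint to $D^2g+B\ge0$, and take a supergradient of the value at $B=0$. This gives (3.2) with marks $\xi_i/\sigma$ and force $\mu\sum_i(\widehat g-g_0)(y_i)\delta_{y_i}$. The function $|y|^2/2$ is feasible for $B=-I$. Comparing values gives $\int\operatorname{tr}S\le Cn/\mu\le Ch^{12}$, with probability tending to one.

Seijo and Sen [18, Theorem 3.1] prove that the largest version $\widehat\phi_n$ of the LSE converges almost surely to $f_0$, uniformly on compact subsets of the interior of $\Omega$. Their conditions are i.i.d. data, a finite second moment, and a design law equivalent to Lebesgue measure on $\Omega$. Every other version is then consistent too, because
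$$2\widehat\phi_n(X_i)-\widehat\phi_n(2X_i-x)\le\widehat f_n(x)\le\widehat\phi_n(x),$$
and $X_i$ can be chosen near $x$.

We next improve consistency to a rate. Let $v=\widehat g-g_0$. Work on a ball of radius $r_0h^2$, with $r_0$ fixed and small, so that $D^2g_0$ is a field there. Suppose $|v|\le a=\varepsilon h^4$ on a concentric ball, with $\varepsilon$ small and $a\ge h^2$. Suppose $|v(z)|>a/2$ at a point farther than $\varepsilon^{1/4}h^2$ from its boundary.

Repeat the proof of Lemma A.2 with a weight at scale $C\sqrt a$, centred at $z$ and cut off at distance $\varepsilon^{1/4}h^2/2$. The cut-off is compensated by taking $B=C\exp(-\varepsilon^{-1/4}/C)I$. W.o.p., every ball of radius at least $h/C$ in this region contains a number of points comparable to its volume. We obtain
$$\mu a^4\le\ell^Ca^2+Ch^{12}\exp(-\varepsilon^{-1/4}/C).$$
Since $\mu a^4=\varepsilon^4h^{12}$, this is impossible when $\varepsilon$ is small and $a\ge\ell^Ch^2$. So the bound can be halved repeatedly, starting from consistency. The losses in radius form a geometric series. With probability tending to one,
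$$|\widehat g-g_0|\le\ell^Ch^2\qquad\text{on }\mathbb B(0,r_0h^2/2).\tag{D.1}$$

Let $\beta\in(0,1]$ be a common Hölder exponent in Assumptions A and B. The cube of side $\Lambda^2h$ centred at $0$ has design probability $o(1)$. The data in it can therefore be coupled, with probability tending to one, to a marked Poisson process of intensity $1+O(h^{-\beta/2})$. That process arises from a unit Poisson process by adding and deleting Poisson processes of intensity $O(h^{-\beta/2})$. By Lemma A.1 and rescaling, these changes contribute at most $\ell^Ch^{-\beta/4}\int\chi$ to (3.2).

Put $u=\widehat g-|y|^2/2$. On the cube, $|g_0-|y|^2/2|\le h^{2-\beta+o(1)}$. By (D.1), $|u|\le\ell^Ch^2$ and $|\nabla u|\le\ell^Ch$ there. Counting points in cubes of side $h^{1/2}$ shows that the empirical force can be replaced by $\mu u$, at a cost of $h^{-\beta/2+o(1)}\int\chi$. Thus $u$ is an approximate solution on $\mathbb B(0,\Lambda h)$, with mass $\mu$ and field $I$.

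### D.2. Proof of Theorems 2.1 and 2.2

By Theorem 3.1(1), $c^2\sim\log n/(12\pi^2)$. Therefore
$$\lambda(\kappa/\mu)^{1/4}\sim h_n,\qquad\frac{\lambda^4}{6\pi^2c\mu}\sim\tau_n^2 .$$
Theorem 3.1(2) allows us to replace $\widehat f_n-f_0$ by $\lambda^2\bar\zeta$, with errors $o_{\mathbf P}(\tau_n)$ for the value and $o_{\mathbf P}(\tau_n/h_n)$ for the gradient.

The function $\lambda^2\bar\zeta$ differs from $\mathbb L_n$ through the smoothing $\mathsf P_{h/\Lambda}$, a factor $1+o(1)$ in the bandwidth, the periodization, and the coupling. Both $\mathsf K$ and $\nabla\mathsf K$ lie in $L^2$ and decay exponentially. So each of these changes has variance $o(\tau_n^2)$ for the value and $o(\tau_n^2/h_n^2)$ for the gradient. This proves Theorem 2.1.

Plancherel's identity gives
$$\int\mathsf K^2=\frac1{32\pi^2},\qquad\int\mathsf K\,\nabla\mathsf K=0,\qquad\int\nabla\mathsf K\,\nabla\mathsf K^\top=\frac\pi8\cdot\frac1{32\pi^2}\,I .$$
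Since $nh_n^4\to\infty$, the Lindeberg central limit theorem yields (2.2).

Now suppose $x_0=m_0$. By Theorem 3.1 and (C.8), $|u|\le R_\mu^2/8$ on $\mathbb B(0,R_\mu)$ with probability tending to one. By convexity, every minimizer $\widehat y$ of $\widehat g=|y|^2/2+u$ lies in this ball. There $-\widehat y$ is a subgradient of $u$, so $|\widehat y|\le p_0^CR_\mu/c$. The bound on $D^2\bar\zeta$ in (C.8) now gives
$$\widehat y=-\nabla\bar\zeta(0)+o_{\mathbf P}(R_\mu/c).$$
Since $H_0^{1/2}(\widehat m_n-m_0)=\lambda\widehat y$, this proves (2.3). ∎

### D.3. Proof of Theorem 2.3

We have $b_n=o(h_n)$, and in the anti-mode case $|\widehat m_n-m_0|=o_{\mathbf P}(b_n)$. By Theorem 3.1 and (C.8),
$$\sup_{|x-x_0|\le h_n}|\widehat f_n(x)-f_0(x)|=O_{\mathbf P}(p_0^C\tau_n)=o_{\mathbf P}(b_n^2).$$
Hence $\widehat H\to H_0$ in probability. Since $nb_n^4\to\infty$, the law of large numbers and the same bound give $\widehat p\to p_X(x_0)$ and $\widehat\sigma\to\sigma$. For the centre $\widehat m_n$, sandwich the window between two deterministic windows. Slutsky's lemma and Theorem 2.2 complete the proof. ∎

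## References

1. L. Ambrosio, F. Stra and D. Trevisan. A PDE approach to a 2-dimensional matching problem. *Probab. Theory Related Fields* 173 (2019).
2. S. Armstrong, S. Ferguson and T. Kuusi. Homogenization, linearization, and large-scale regularity for nonlinear elliptic equations. *Comm. Pure Appl. Math.* 74 (2021).
3. S. Armstrong and C. Smart. Quantitative stochastic homogenization of convex integral functionals. *Ann. Sci. Éc. Norm. Supér.* 49 (2016).
4. S. Boucheron, O. Bousquet, G. Lugosi and P. Massart. Moment inequalities for functions of independent random variables. *Ann. Probab.* 33 (2005), 514–560.
5. H. Deng, Q. Han and B. Sen. Inference for local parameters in convexity constrained models. arXiv:2006.10264.
6. H. Deng, Q. Han and C.-H. Zhang. Confidence intervals for multiple isotonic regression and other monotone models. *Ann. Statist.* 49 (2021).
7. P. Ghosal and B. Sen. On univariate convex regression. arXiv:1608.04167.
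8. M. Goldman and M. Huesmann. A fluctuation result for the displacement in the optimal matching problem. arXiv:2105.02915.
9. M. Goldman, M. Huesmann and F. Otto. Quantitative linearization results for the Monge–Ampère equation. arXiv:1905.09678.
10. P. Groeneboom, G. Jongbloed and J. A. Wellner. A canonical process for estimation of convex functions: the "invelope" of integrated Brownian motion $+t^4$. *Ann. Statist.* 29 (2001).
11. P. Groeneboom, G. Jongbloed and J. A. Wellner. Estimation of a convex function: characterizations and asymptotic theory. *Ann. Statist.* 29 (2001).
12. Q. Han and J. A. Wellner. Multivariate convex regression: global risk bounds and adaptation. arXiv:1601.06844.
13. Q. Han and C.-H. Zhang. Limit distribution theory for block estimators in multiple isotonic regression. *Ann. Statist.* 48 (2020).
14. G. Kur, F. Gao, A. Guntuboyina and B. Sen. Convex regression in multidimensions: suboptimality of least squares estimators. arXiv:2006.02044.
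15. E. Lim and P. W. Glynn. Consistency of multidimensional convex regression. *Oper. Res.* 60 (2012).
16. E. Mammen. Nonparametric regression under qualitative smoothness assumptions. *Ann. Statist.* 19 (1991).
17. J. Peng. Sup-norm convergence rates of nonparametric least squares estimators via local perturbations. arXiv:2612.09358.
18. E. Seijo and B. Sen. Nonparametric least squares estimation of a multivariate convex regression function. *Ann. Statist.* 39 (2011); arXiv:1003.4765.
19. B. W. Silverman. Spline smoothing: the equivalent variable kernel method. *Ann. Statist.* 12 (1984).
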